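\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}

\begin{document}

\title[Stable solutions to degenerate or singular Neumann problems]{Regularity and Liouville type theorems for stable solutions to degenerate or singular Neumann problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable solutions to
\[
\mathrm{div}(y^a\nabla U)=0\quad\text{in }\{y>0\},\qquad -y^a\partial_yU=f(U)\quad\text{on }\{y=0\},
\]
the local form of $(-\Delta)^su=f(u)$ in $\R^n$, where $a=1-2s$. We prove a H\"older estimate that does not depend on the nonlinearity, which is only assumed nonnegative and nondecreasing. It holds for $n\le2$ and every $s\in(0,1)$, and for $n<N(s)$, where $N(s)>10s$ is explicit. This gives $n\le 6$ for the half Laplacian, and the optimal range $n\le9$ for $s\ge0.86$. We deduce a Liouville theorem and the boundedness of extremal solutions in convex domains. The method combines a dual form of stability with a spectral inequality for Riesz potentials.
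\end{abstract}

\maketitle

\section{Introduction and main results}

Write $z=(x,y)\in\R^n\times\R$, fix $a\in(-1,1)$, and put
\[
s=\frac{1-a}2\in(0,1),\qquad h=\frac{n-2s}{2}.
\]
The operator $\mathcal L_a=\mathrm{div}(|y|^a\nabla\,\cdot\,)$ is degenerate on $\Sigma=\{y=0\}$ if $a>0$, and singular there if $a<0$. The subject of this paper is the nonlinear Neumann problem
\begin{equation}\label{P}
\begin{cases}
\mathcal L_aU=0&\text{in }B_1^+,\\
-\lim_{y\to0}y^a\partial_yU=f(U)&\text{on }\partial^0B_1^+.
\end{cases}
\end{equation}
By the extension theorem of Caffarelli and Silvestre \cite{CS}, it is the local form of the equation $(-\Delta)^su=f(u)$.

The linear theory is well understood. Sire, Terracini and Vita \cite{STV} proved that even solutions to $\mathcal L_aU=0$ are smooth across $\Sigma$, and that solutions with Neumann datum in $L^p$, $p>n/(1-a)$, are H\"older continuous. When $f$ grows faster than the critical power, finite energy does not give this integrability, and solutions can be unbounded. The natural question is whether \emph{stability}, that is, nonnegativity of the second variation, restores regularity whatever the nonlinearity.

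For the Laplacian this is the problem of Brezis on extremal solutions. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} solved it: stable solutions are H\"older continuous for every $f\geq0$ if $n\le9$, and may be unbounded if $n\ge10$. In the fractional case the expected threshold comes from the following example.

\begin{Example}[see \cite{RO}]\label{ex}
For $n>2s$, the function $-2s\log|x|$ solves $(-\Delta)^su=\lambda e^u$ for a suitable $\lambda>0$. It is stable unless
\begin{equation}\label{conj}
\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac{n-2s}2)}>\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.
\end{equation}
Inequality \eqref{conj} holds for $n\le7$, for $n=8$ if $s>0.282\ldots$, and for $n=9$ if $s>0.632\ldots$. It fails for every $s$ when $n\ge10$.
\end{Example}

Stable solutions are expected to be bounded under \eqref{conj}. To our knowledge, the results available for a general nonlinearity and without symmetry are two, and both require $f$ to be convex. Ros-Oton and Serra \cite{RS} proved that extremal solutions are bounded if $n<4s$. Cabr\'e and Sanz-Perela \cite{CSP} proved a universal H\"older estimate for $s=1/2$ and $n\le4$. The range $n<10s$ is reached in \cite{RS} when $ff''/(f')^2$ has a limit at infinity. More is known for radial solutions \cite{CDDS,SP} and for the exponential nonlinearity \cite{RO,HY}.

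Our main result treats all values of $s$ and requires no convexity. Set
\[
N(s)=2s+2\sqrt{8s-2+2\sqrt{32s^2-8s+1}}.
\]
For $n>2s$, the condition $n<N(s)$ is equivalent to
\begin{equation}\label{range}
h^2(h^2+4)<16s\,(h^2+4s).
\end{equation}
The function $N$ is increasing, $N(s)>10s$ on $(0,1)$, and $N(1)=10$.

\begin{Theorem}\label{main}
Let $a\in(-1,1)$, and assume that $n\le2$ or $n<N(s)$. There is $\alpha=\alpha(n,a)\in(0,1)$ with the following property. Let $f\in C^1(\R)$ be nonnegative and nondecreasing, and let $U$ be a bounded stable solution to \eqref{P}. Then, for every $\beta>1$,
\[
\|U\|_{C^{0,\alpha}(B_{1/2}^+)}\le c\,\|U\|_{L^\beta(B_1^+,\,y^a\mathrm dz)},
\]
where $c$ depends on $n$, $a$ and $\beta$ only. If $n\le2$, one can take $\alpha=s$.
\end{Theorem}

In particular, the theorem applies in the following cases.
\[
\begin{array}{c|cccccccc}
n&1,2&3&4&5&6&7&8&9\\ \hline
s&\text{all}&\ge0.23&\ge0.31&\ge0.40&\ge0.50&\ge0.61&\ge0.73&\ge0.86
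\end{array}
\]
By Example \ref{ex}, the range $n\le9$ obtained for $s\ge0.86$ is optimal. We do not reach the whole range \eqref{conj}: for $s=1/2$, for instance, we obtain $n\le6$, and we leave $n=7,8$ open.

Since the estimate is independent of $f$, it can be rescaled and passed to limits. This has two consequences. In both, $n$, $s$, $\alpha$ and $f$ are as in Theorem \ref{main}.

\begin{Theorem}[Liouville theorem]\label{liouville}
Let $U$ be a stable solution to \eqref{P} in every half ball of $\R^{n+1}_+$, with $|U(z)|\le C(1+|z|)^\gamma$ for some $\gamma<\alpha$. Then $U$ is constant.
\end{Theorem}

\begin{Theorem}\label{frac}
\leavevmode
\begin{itemize}
\item[i)] Every bounded stable solution to $(-\Delta)^su=f(u)$ in the unit ball $B_1'$ of $\R^n$ satisfies
\[
\|u\|_{C^{0,\alpha}(B'_{1/2})}\le c(n,s)\int_{\R^n}\frac{|u(x)|}{1+|x|^{n+2s}}\,\mathrm dx.
\]
\item[ii)] Assume also that $f(0)>0$ and $f(t)/t\to+\infty$ as $t\to+\infty$. Let $\Omega\subset\R^n$ be a smooth bounded domain, and let $u^*$ be the extremal solution to
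\begin{equation}\label{gelfand}
(-\Delta)^su=\lambda f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^n\setminus\Omega.
\end{equation}
Then $u^*\in C^{0,\alpha}_{\rm loc}(\Omega)$. If $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$.
\end{itemize}
\end{Theorem}

The proof has four steps.
\begin{enumerate}
\item By the theory of even solutions in \cite{STV}, $U$ is the Riesz potential of its Neumann datum $\mu=f(U)\ge0$, up to a smooth term. It therefore suffices to bound $\mu$ in a Morrey space.
\item Since $f'\ge0$, stability has a dual form, which involves the Green function in place of the energy. Tested with a weighted radial derivative of $U$, it becomes a quadratic inequality for $\mu$ in which $f$ no longer appears.
\item We diagonalize this quadratic form, and prove that it controls a weighted Riesz energy of $\mu$ under \eqref{range}. This is the main step. In the plane we use the full gradient as a test function instead.
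\item The Riesz energy is bounded by the mass of $\mu$ times its Morrey norm, which closes the estimate.
\end{enumerate}

Several ingredients are borrowed. The test function $|x|^{-h}x\cdot\nabla u$ comes from \cite{CC,CFRS}, and was used in the extension in \cite{CSP}. The test function $|\nabla u|$ goes back to \cite{SZ}; for nonlocal arguments in the spirit of our planar one, see \cite{CSV}. The dual form of stability is the Birman--Schwinger principle. What is new is its use in this problem, together with the spectral inequality of Section \ref{sec:spectral}. The dual form controls all the angular modes of the solution, and this is what takes the estimate beyond $n=10s$.

\medskip
\noindent{\bf Notations.}
\smallskip

\begin{tabular}{ll}
$B_r^+=B_r\cap\{y>0\}$ & half ball in $\R^{n+1}$\\
$B_r'=\partial^0B_r^+$ & its flat boundary, identified with a ball in $\R^n$\\
$H^{1,a}(B_1^+)$ & Sobolev space with weight $y^a$\\
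$u=U(\cdot,0)$ & trace of the solution\\
$\mu=f(u)$, $\ V=f'(u)$ & Neumann datum and linearized potential\\
$\mu(S)=\int_S\mu\,\mathrm dx$ & mass of a set $S\subset\R^n$\\
$D=x\cdot\nabla_x$ & radial derivative in $\R^n$\\
$\langle\cdot,\cdot\rangle$ & scalar product of $L^2(\R^n)$
\end{tabular}

\section{Functional setting and preliminary results}

\subsection{Stable solutions}

\begin{Definition}
A bounded function $U\in H^{1,a}(B_1^+)$ is a solution to \eqref{P} if
\[
\int_{B_1^+}y^a\nabla U\cdot\nabla\Phi=\int_{B_1'}f(u)\Phi\qquad\text{for all }\Phi\in C_c^\infty(B_1^+\cup B_1').
\]
It is \emph{stable} if, for the same test functions,
\begin{equation}\label{stab}
\int_{B_1'}f'(u)\Phi^2\le\int_{B_1^+}y^a|\nabla\Phi|^2.
\end{equation}
\end{Definition}

A stable solution with $n=1$ is also a stable solution with $n=2$, constant in $x_2$: apply \eqref{stab} on each slice. We therefore assume $n\ge2$, so that $h>0$. We may also assume $1<\beta<1+1/h$. From now on $f$ and $U$ are as in Theorem \ref{main},
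\[
\Lambda=\|U\|_{L^\beta(B_1^+,\,y^a\mathrm dz)},
\]
and constants depend only on $n$, $a$ and $\beta$.

\subsection{Reduction to a Riesz potential}
Let $k(z)=c_{n,a}|z|^{-2h}$ be the fundamental solution of the Neumann problem. Thus, for bounded $m$ with compact support in $\R^n$, the function
\[
(k*m)(z)=\int_{\R^n}k(x-x',y)\,m(x')\,\mathrm dx'
\]
is $\mathcal L_a$-harmonic in $\{y>0\}$ and has Neumann datum $m$. Its trace $Im$ is a multiple of the Riesz potential of order $2s$. We write $k(x)$ for $k(x,0)$. By scaling,
\begin{equation}\label{comm}
D(Im)=I(Dm)+2s\,Im\qquad\text{for }m\in C^1_c(\R^n).
\end{equation}

We use the following result from \cite[Theorems 1.1 and 1.2]{STV}. An even energy solution $W$ to $\mathcal L_aW=0$ in a ball is smooth, and its $C^1$ norm in any smaller concentric ball is bounded by $C\|W\|_{L^\beta(|y|^a\mathrm dz)}$. Applied to difference quotients, this also bounds $\nabla_x^2W$.

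Fix $\chi\in C_c^\infty(B'_{7/8})$ with $0\le\chi\le1$ and $\chi=1$ on $B'_{3/4}$. Set
\[
m=\chi\mu,\qquad E=\langle m,Im\rangle,\qquad U_0=U-k*m,\qquad u_0=U_0(\cdot,0).
\]

\begin{Lemma}\label{decomp}
We have $u,\mu\in C^1(B_1')$, and
\[
\mu(B'_{7/8})+\|U_0\|_{C^1(B^+_{1/2})}+\|u_0\|_{C^2(B'_{1/2})}\le C\Lambda.
\]
\end{Lemma}

\begin{proof}
Take $\Phi\in C_c^\infty(B_1)$ nonnegative, even in $y$, and equal to $1$ on $B_{7/8}$. Then $|\mathcal L_a\Phi|\le C|y|^a$. Since $\mu\ge0$, testing the equation with $\Phi$ gives $\mu(B'_{7/8})\le C\Lambda$.

Because $2h\beta<2h+2=n+1+a$, Minkowski's inequality gives $\|k*m\|_{L^\beta(B_1^+,y^a\mathrm dz)}\le C\Lambda$. The function $U_0$ has zero Neumann datum on $B'_{3/4}$, so its even extension is $\mathcal L_a$-harmonic in $B_{3/4}$. The bounds on $U_0$ follow from \cite{STV}.

Finally, the same decomposition holds around any point of $B_1'$. The operator $I$ gains $2s$ derivatives in H\"older spaces of noninteger order, and $f\in C^1$. Starting from $\mu\in L^\infty$, finitely many iterations give $u\in C^1$, and hence $\mu\in C^1$.
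\end{proof}

\subsection{The dual form of stability}
Consider the mixed problem in $B_1^+$, with Neumann datum on $B_1'$ and zero Dirichlet datum on the spherical boundary. By the method of images, its Green function restricted to $B_1'\times B_1'$ is
\[
G(x,x')=k(x-x')-k_0(x,x'),\qquad k_0(x,x')=c_{n,a}\big(1-2x\cdot x'+|x|^2|x'|^2\big)^{-h}.
\]
The kernel $k_0$ is smooth in $B_1'\times B_1'$. Moreover $G\ge0$, and $G(x,x')\ge c\,k(x-x')$ for $x,x'\in B'_{1/4}$.

\begin{Lemma}\label{dual}
For every $\varphi\in L^2(B_1')$ with compact support,
\[
\iint G(x,x')\,(V\varphi)(x)\,(V\varphi)(x')\,\mathrm dx\,\mathrm dx'\le\int V\varphi^2.
\]
\end{Lemma}

\begin{proof}
Let $W$ solve the mixed problem with datum $V\varphi$. The left hand side equals $\int_{B_1^+}y^a|\nabla W|^2=\int_{B_1'} V\varphi W$. By density, \eqref{stab} applies to $W$. Since $V\ge0$,
\[
\int V\varphi W\le\Big(\int V\varphi^2\Big)^{1/2}\Big(\int VW^2\Big)^{1/2}\le\Big(\int V\varphi^2\Big)^{1/2}\Big(\int y^a|\nabla W|^2\Big)^{1/2}.\qedhere
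\]
\end{proof}

We shall apply the lemma with $\varphi$ built from $\nabla u$. The identity $V\nabla u=\nabla\mu$ then removes $f$ from the inequality.

\section{A spectral inequality}\label{sec:spectral}

For a weight $w$ and $p,q\in C_c^1(\R^n)$, define the symmetric bilinear form
\begin{equation}\label{Q}
\Q_w(p,q)=\langle wDp,\,I(wDq)\rangle-\frac12\int w^2\big(Dp\,D(Iq)+Dq\,D(Ip)\big),
\end{equation}
and write $\Q_w(p)=\Q_w(p,p)$. This section is devoted to the following result.

\begin{Proposition}\label{spectral}
Let $n\ge3$ satisfy \eqref{range}. There are $\varepsilon\in(0,\min\{1,2s\})$ and $c>0$ such that, with $\eta(x)=|x|^{-h-\varepsilon}$,
\[
\Q_\eta(p)\ge c\,\langle\eta p,\,I(\eta p)\rangle\qquad\text{for all }p\in C^1_c(\R^n).
\]
\end{Proposition}

\subsection{An infinite product}
Set
\[
\kappa=\frac{s(h^2+4)}{h^2+4s}\in(0,1),\qquad\text{so that}\qquad\frac{\kappa}{1-\kappa}=\frac s{1-s}\Big(1+\frac4{h^2}\Big).
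\]
Condition \eqref{range} says exactly that $\kappa h^2<16s^2$.

\begin{Lemma}\label{product}
Let $H\in[h,h+1)$, $\tau\ne0$, and
\[
A(b)=\frac{(b^2+\tau^2)^2}{(b^2+\tau^2-H^2)^2+4H^2\tau^2}.
\]
Then, for every $b\ge h+1$,
\[
\Pi(b):=\prod_{j=0}^\infty\frac{A(b+2j)}{A(b+2j+2s)}\le\min\Big\{1+\frac{\kappa H^2}{4\tau^2},\ \frac{b^4}{(b^2-H^2)^2}\Big\}.
\]
\end{Lemma}

\begin{proof}
Put $P=b^2+\tau^2$ and $P_*=H^2+4\tau^2$. Then
\[
A=\frac{P^2}{\Delta(P)},\qquad \Delta(P)=P^2-2H^2P+H^2P_*.
\]
As a function of $P$, $A$ increases up to $P_*$, where it equals $1+H^2/(4\tau^2)$, and then decreases to $1$. Let $\overline A(b)=\sup_{b'\ge b}A(b')$. Since $A/\overline A$ is nondecreasing, replacing $A$ by $\overline A$ can only increase the product. As $\overline A$ is nonincreasing, we get $\Pi(b)\le\overline A(b)\le b^4/(b^2-H^2)^2$, which is the second bound.

For the first bound, write $A_0=\overline A(b)$, $A_1=\overline A(b+2s)$ and $A_2=\overline A(b+2)$. It suffices to prove, for every $b\ge h+1$, that
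\[
\frac{A_0}{A_1}\le\frac{1+\kappa(A_0-1)}{1+\kappa(A_2-1)},
\]
because the product of the right hand sides telescopes. This inequality is equivalent to
\begin{equation}\label{block}
(1-\kappa)(A_0-A_1)\le\kappa A_0(A_1-A_2).
\end{equation}

Let $P_0=\max\{b^2+\tau^2,P_*\}$, $P_1=(b+2s)^2+\tau^2$ and $P_2=(b+2)^2+\tau^2$. If $P_1\le P_*$, then $A_0=A_1$ and \eqref{block} is trivial. Otherwise $P_*\le P_0<P_1<P_2$ and $A_i=P_i^2/\Delta(P_i)$, so that
\[
A_i-A_{i+1}=\frac{H^2(P_{i+1}-P_i)P_iP_{i+1}}{\Delta(P_i)\Delta(P_{i+1})}\Big(2-\frac{P_*}{P_i}-\frac{P_*}{P_{i+1}}\Big),\qquad i=0,1.
\]
The last factor is positive, and it is larger for $i=1$ than for $i=0$. Hence
\[
\frac{A_0-A_1}{A_0(A_1-A_2)}\le\frac{P_1-P_0}{P_2-P_1}\cdot\frac{\Delta(P_2)}{P_0P_2}.
\]
The first factor on the right is at most
\[
\frac{s(b+s)}{(1-s)(b+1+s)}\le\frac{s}{1-s}\cdot\frac{b+1}{b+2}.
\]
For the second we use $\Delta(P_2)/P_2\le P_2-H^2$, $P_2-P_0\le4b+4$, $P_0\ge b^2$ and $H\ge h$. These give
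\[
\frac{\Delta(P_2)}{P_0P_2}\le\max\Big\{1,\frac{(b+2)^2-h^2}{b^2}\Big\}.
\]
Thus \eqref{block} follows once we know that $\frac{b+1}{b+2}\cdot\frac{(b+2)^2-h^2}{b^2}\le1+\frac4{h^2}$, that is,
\begin{equation}\label{elem}
3b+2\le\frac{b+1}{b+2}\,h^2+\frac{4b^2}{h^2}.
\end{equation}

If $b\ge10/3$, the right hand side of \eqref{elem} is at least $4b\sqrt{13/16}=\sqrt{13}\,b\ge3b+2$. If $b<10/3$, it is decreasing in $h$ as long as $h^2\le2b$, and in particular for $h\le b-1$. So we may take $h=b-1=:t\in(0,7/3)$. Now $\frac{t+2}{t+3}t^2\ge3t-3$: this is trivial for $t\le1$, and follows from $\frac34t^2\ge3t-3$ for $t\ge1$. Also $4(1+1/t)^2\ge8$, since $t<1+\sqrt2$. The sum of the two bounds is $3t+5=3b+2$.
\end{proof}

\subsection{Proof of Proposition \ref{spectral}}

\noindent{\bf Step 1: diagonalization.} We recall the classical action of the Riesz potential on homogeneous functions (see for instance \cite{DKK}). If $Y$ is a spherical harmonic of degree $\ell$ on $S^{n-1}$ and $-2h<\mathrm{Re}\,\omega<0$, then $I(r^{\omega-2s}Y)=g_\ell(\omega)\,r^\omega Y$, where
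\[
g_\ell(\omega)=C_{n,a}\,\frac{\Gamma(\frac{\ell-\omega}2)\,\Gamma(\frac{\ell+\omega}2+h)}{\Gamma(\frac{\ell-\omega}2+s)\,\Gamma(\frac{\ell+\omega}2+h+s)},\qquad C_{n,a}>0.
\]
Note that $\gamma_\ell(\tau):=g_\ell(-h+i\tau)>0$, and that $\omega g_\ell(\omega)$ is holomorphic in the strip $-2h<\mathrm{Re}\,\omega<1$.

Expand $p=\sum_Yp_Y(r)Y$ in an orthonormal basis of real spherical harmonics, and let
\[
\hat p_Y(\omega)=\int_0^\infty r^{2s-\omega}p_Y(r)\,\frac{\mathrm dr}r,\qquad\mathrm{Re}\,\omega<2s.
\]
Replacing $p$ by $Dp$ multiplies $\hat p_Y$ by $\omega-2s$. For $-2h<\mathrm{Re}\,\omega<0$ we have
\[
\int_0^\infty r^{-\omega}\big(D(Ip)\big)_Y\,\frac{\mathrm dr}r=\omega g_\ell(\omega)\hat p_Y(\omega).
\]
Since $D(Ip)=O(|x|)$ at the origin, this identity extends by analyticity to $\mathrm{Re}\,\omega<\min\{1,2s\}$.

From now on $\omega=\varepsilon+i\tau$. Plancherel's theorem in the variable $\log r$ gives
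\begin{align*}
\langle\eta p,I(\eta p)\rangle&=\frac1{2\pi}\sum_Y\int_\R\gamma_\ell(\tau)\,|\hat p_Y(\omega)|^2\,\mathrm d\tau,\\
\Q_\eta(p)&=\frac1{2\pi}\sum_Y\int_\R\Big(|\omega-2s|^2\gamma_\ell(\tau)-\mathrm{Re}\big[(\overline\omega-2s)\,\omega g_\ell(\omega)\big]\Big)|\hat p_Y(\omega)|^2\,\mathrm d\tau.
\end{align*}
For $X,Z\ge0$ we have $X^2-XZ\ge(X^2-Z^2)/2$. It therefore suffices to find $\varepsilon>0$ and $c>0$ such that
\begin{equation}\label{symbol}
\frac{|\omega g_\ell(\omega)|^2}{\gamma_\ell(\tau)^2}\le|\omega-2s|^2-c\qquad\text{for all }\ell\ge0,\ \tau\ne0.
\end{equation}

\smallskip
\noindent{\bf Step 2: the modes $\ell\ge1$.} Put $b=\ell+h$, $H=h+\varepsilon$ and $\zeta=H+i\tau$, with $\varepsilon\le1/2$. By Euler's product for the Gamma function,
\[
\frac{g_\ell(\omega)}{\gamma_\ell(\tau)}=\prod_{j=0}^\infty\frac{(b+2j)^2+\tau^2}{(b+2j)^2-\zeta^2}\cdot\frac{(b+2j+2s)^2-\zeta^2}{(b+2j+2s)^2+\tau^2}.
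\]
The squared modulus of this product is $\Pi(b)$. By the two bounds of Lemma \ref{product}, the left hand side of \eqref{symbol} is
\[
(\tau^2+\varepsilon^2)\,\Pi(b)\le\tau^2+\frac{\kappa(h+\varepsilon)^2}4+C\varepsilon^2.
\]
On the other hand, $|\omega-2s|^2=\tau^2+(2s-\varepsilon)^2$. Since $\kappa h^2<16s^2$, \eqref{symbol} holds for all $\ell\ge1$ if $\varepsilon$ is small.

\smallskip
\noindent{\bf Step 3: the mode $\ell=0$.} For $t>0$ let
\[
\phi(t)=\log\bigg|\frac{\Gamma(\frac{t+i\tau}2)}{\Gamma(\frac{t+i\tau}2+s)}\bigg|.
\]
From $\Gamma(v+1)=v\Gamma(v)$ we get
\[
\frac{|\omega g_0(\omega)|}{\gamma_0(\tau)}=|\omega-2s|\,e^{-\Psi(\tau)},\qquad\Psi(\tau)=2\phi(h)-\phi(2-\varepsilon)-\phi(2h+\varepsilon).
\]
So \eqref{symbol} follows if $\Psi(\tau)\ge c/(1+\tau^2)$. Gauss's integral for the digamma function gives
\[
\phi'(t)=-\int_0^\infty e^{-(t-1+s)v}\cos(\tau v)\,\frac{\sinh sv}{\sinh v}\,\mathrm dv,
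\]
and we have the classical Fourier transform
\[
\frac{\sinh sv}{\sinh v}=\int_\R\varrho(\sigma)\cos(\sigma v)\,\mathrm d\sigma,\qquad\varrho(\sigma)=\frac{\sin\pi s}{2(\cosh\pi\sigma+\cos\pi s)}>0.
\]
Hence, for $t>1-s$,
\[
\phi'(t)=-\int_\R\varrho(\sigma)\,\frac{t-1+s}{(t-1+s)^2+(\tau+\sigma)^2}\,\mathrm d\sigma.
\]
Integrating in $t$, we find $\Psi=\varrho*L$, where
\[
L(\tau)=\frac12\log\frac{(t_1^2+\tau^2)(t_2^2+\tau^2)}{(t_0^2+\tau^2)^2}
\]
and $t_0=h-1+s$, $t_1=1+s-\varepsilon$, $t_2=2h-1+s+\varepsilon$. Here $t_0=n/2-1>0$.

If $t_1t_2>t_0^2$, then also $t_1^2+t_2^2>2t_0^2$. In that case $L(\tau)\ge c/(1+\tau^2)$, and the same bound holds for $\Psi$ with a smaller $c$. It remains to check that $t_1t_2>t_0^2$ for $\varepsilon=0$, where
\[
t_1t_2-t_0^2=4h-h^2-2(1-s).
\]
(Positivity of this quantity is the dimensional condition found in \cite{SP} for radial solutions.) If $h<2$, it exceeds $2h-h^2>0$, because $1-s<h$. If $h\ge2$, note that \eqref{range} implies $s>h^2/16$, and in particular $h<4$. So it exceeds
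\[
4h-2-\tfrac78h^2=(4-h)\big(\tfrac78h-\tfrac12\big)>0.
\]
This completes the proof. \qed

\section{Local bounds for the Neumann datum}

We now bound the mass of $\mu$ in small balls in terms of its Riesz energy $E$.

\begin{Proposition}\label{key}
Let $n=2$ and $\varepsilon=s$, or let $n\ge3$ and $\varepsilon$ be as in Proposition \ref{spectral}. Then
\[
\mu(B'_\rho)\le C\big(\sqrt E+\Lambda\big)\rho^{2h+\varepsilon}\qquad\text{for }0<\rho\le1/2.
\]
\end{Proposition}

Fix $\psi\in C_c^\infty(B'_{1/2})$ with $0\le\psi\le1$ and $\psi=1$ on $B'_{1/4}$. We shall use the following observation. If $w$ is smooth, then on compact sets the second derivatives of $(w(x)-w(x'))^2k(x-x')$ and the first derivatives of $(w(x)-w(x'))k(x-x')$ are bounded by $Ck(x-x')$. These bounds hold in the sense of distributions, since $2h<n$.

\subsection{Dimensions $n\ge3$}
Let $w=\psi\eta$, and put
\[
T=\int\big(\eta+|x|\eta^2\big)\,m.
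\]

\noindent{\bf Step 1: testing stability.} The function $\varphi=wDu$ is in $L^2$, because $|\varphi|\le C_U|x|^{1-h-\varepsilon}$. We have
\[
V\varphi=wDm,\qquad V\varphi^2=w^2Dm\,\big(D(Im)+Du_0\big).
\]
So Lemma \ref{dual} reads
\[
\Q_w(m)\le\iint k_0(x,x')\,(wDm)(x)\,(wDm)(x')+\int w^2Dm\,Du_0.
\]
On the right we integrate by parts, removing $D$ from $m$. We use $|Dw|\le C\eta$ and, by Lemma \ref{decomp}, $|Du_0|+|D(Du_0)|\le C\Lambda|x|$. The result is
\begin{equation}\label{upper}
\Q_w(m)\le C(T^2+\Lambda T).
\end{equation}

\smallskip
\noindent{\bf Step 2: removing the cut-off.} By a smooth partition of unity, write $m=m_1+m_2+m_3$ with $m_i\ge0$ and
\[
\mathrm{supp}\,m_1\subset B'_{1/16},\qquad\mathrm{supp}\,m_2\subset B'_{1/4}\setminus B'_{1/32},\qquad\mathrm{supp}\,m_3\cap B'_{1/8}=\emptyset.
\]
Let $m_0=m_1+m_2$. Then $m_0=\mu$ on $B'_{1/8}$, and $w=\eta$ on the support of $m_0$. Therefore
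\begin{equation}\label{split}
\Q_w(m)=\Q_\eta(m_0)+2\Q_w(m_1,m_3)+\Q_w(2m_2+m_3,m_3).
\end{equation}

Consider first $\Q_w(m_1,m_3)$. The functions $Im_3$ and $I(wDm_3)$ are bounded by $C\Lambda$ in $C^2(B'_{1/16})$. The function $Im_1$ is bounded by $C\int m_1\le CT$ in $C^2$ outside $B'_{1/8}$. Integrating by parts in \eqref{Q}, we get
\[
|\Q_w(m_1,m_3)|\le C\Lambda T.
\]

For the last term in \eqref{split}, let $p,q\ge0$ be supported in $B'_{7/8}\setminus B'_{1/32}$, where $w$ is smooth. By \eqref{comm},
\begin{align*}
\Q_w(p,q)=&-\frac12\iint\big(w(x)-w(x')\big)^2k(x-x')\,Dp(x)\,Dq(x')\\
&-s\iint w(x)^2\,k(x-x')\,(D_x+D_{x'})\big[p(x)q(x')\big]\\
&-s\iint\big(w(x')^2-w(x)^2\big)k(x-x')\,p(x)\,Dq(x').
\end{align*}
We move all the derivatives onto the kernels. In the first and third lines we use the observation above. In the second we use $(D_x+D_{x'})k(x-x')=-2h\,k(x-x')$. We obtain $|\Q_w(p,q)|\le C\langle p,Iq\rangle$. Hence the last term in \eqref{split} is at most $CE$ in absolute value.

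\smallskip
\noindent{\bf Step 3: conclusion.} Let $\mathcal E=\langle\eta m_0,I(\eta m_0)\rangle$, which is finite because $m_0$ is bounded and $\varepsilon<2s$. Proposition \ref{spectral}, \eqref{upper} and Step 2 give
\begin{equation}\label{almost}
\mathcal E\le C(E+T^2+\Lambda^2).
\end{equation}
Since $\mu\ge0$, restricting the double integral in $\mathcal E$ to $B'_\rho\times B'_\rho$ shows that
\begin{equation}\label{morrey}
\mu(B'_\rho)\le C\sqrt{\mathcal E}\,\rho^{2h+\varepsilon}\qquad\text{for }\rho\le1/8.
\end{equation}
Summing \eqref{morrey} over dyadic annuli, we find for $\delta\le1/8$ that
\[
T\le C\big(\delta^h+\delta^{1-\varepsilon}\big)\sqrt{\mathcal E}+C_\delta\Lambda.
\]
With $\delta$ small, \eqref{almost} becomes $\mathcal E\le C(E+\Lambda^2)$. Now \eqref{morrey} proves the proposition for $\rho\le1/8$, and Lemma \ref{decomp} covers the larger radii. \qed

\subsection{The planar case}
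Here $h=1-s$. Put $K=\sqrt E+\Lambda$. We apply Lemma \ref{dual} to $\varphi=\psi|\nabla u|$, for which $V\varphi=\psi|\nabla m|$ and $V\varphi^2=\psi^2\nabla m\cdot\nabla u$. Subtracting $\iint G\,(\psi\nabla m)(x)\cdot(\psi\nabla m)(x')$ from both sides, we get
\begin{align*}
\iint G(x,x')\,&\psi(x)\psi(x')\Big(|\nabla m(x)||\nabla m(x')|-\nabla m(x)\cdot\nabla m(x')\Big)\\
\le{}&\frac12\iint\big(\psi(x)-\psi(x')\big)^2k(x-x')\,\nabla m(x)\cdot\nabla m(x')\\
&+\iint k_0(x,x')\,(\psi\nabla m)(x)\cdot(\psi\nabla m)(x')+\int\psi^2\,\nabla m\cdot\nabla u_0.
\end{align*}
After integration by parts, the right hand side is at most $CK^2$. The integrand on the left is nonnegative.

For $\rho\le1/4$, let $\chi_\rho$ be a standard cut-off function supported in $B'_\rho$ and equal to $1$ on $B'_{\rho/2}$. Since $G\ge c\rho^{-2h}$ on $B'_\rho\times B'_\rho$,
\[
\Big(\int\chi_\rho|\nabla m|\Big)^2-\Big|\int\chi_\rho\nabla m\Big|^2\le CK^2\rho^{2h}.
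\]
Rotate the axes so that $\int\chi_\rho\nabla m$ is parallel to $e_1$. By the triangle inequality,
\[
\Big|\int\chi_\rho\partial_1m\Big|^2+\Big(\int\chi_\rho|\partial_2m|\Big)^2\le\Big(\int\chi_\rho|\nabla m|\Big)^2.
\]
Moreover $|\int\chi_\rho\nabla m|\le C\rho\,\Theta(\rho)$, where $\Theta(\rho)=\rho^{-2}\mu(B'_\rho)$. On the square $S=(-\rho/4,\rho/4)^2$ we thus have
\[
\int_S|\partial_2m|\le CK\rho^h,\qquad\int_S|\partial_1m|\le C\rho\,\Theta(\rho)+CK\rho^h.
\]

Let $\overline m(x_1)$ be the mean of $m(x_1,\cdot)$ over $|x_2|<\rho/4$. The second bound gives
\[
\sup_{|x_1|<\rho/4}\overline m\le C\Theta(\rho)+CK\rho^{-s}.
\]
In $S$ we also have
\[
m(x_1,x_2)\le\overline m(x_1)+\int_{-\rho/4}^{\rho/4}|\partial_2m(x_1,t)|\,\mathrm dt.
\]
Integrating over $(-\theta\rho,\theta\rho)^2$ with $\theta<1/4$, and using the first bound, we obtain
\[
\Theta(\theta\rho)\le C_0\,\Theta(\rho)+C\theta^{-1}K\rho^{-s},
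\]
where $C_0$ does not depend on $\theta$. Choose $\theta$ with $C_0\theta^s\le1/2$ and iterate, starting from $\Theta(1/4)\le C\Lambda$. This gives $\rho^s\Theta(\rho)\le CK$. Equivalently, $\mu(B'_\rho)\le CK\rho^{2-s}=CK\rho^{2h+s}$. \qed

\section{Local uniform bounds in H\"older spaces}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varepsilon$ be as in Proposition \ref{key}. We remove the energy from that estimate by a standard scaling argument. Put $\sigma=(2h+2)/\beta$ and $d(x)=1-|x|$, and define
\[
M=\sup\Big\{d(x)^{\sigma+\varepsilon}\,\rho^{-2h-\varepsilon}\,\mu(B'_\rho(x)):\ x\in B_1',\ 0<\rho\le d(x)/4\Big\}.
\]
This number is finite, because $\mu$ is bounded and $\varepsilon<2s$.

Fix $x_0\in B_1'$, let $r=d(x_0)/2$, and consider
\[
\tilde U(x,y)=r^\sigma U(x_0+rx,ry).
\]
It is a stable solution to \eqref{P} with the nonnegative nondecreasing nonlinearity $t\mapsto r^{\sigma+2s}f(r^{-\sigma}t)$, and its weighted $L^\beta$ norm is at most $\Lambda$. We mark with a tilde the objects attached to $\tilde U$. Then
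\[
\tilde\mu(B'_t(x))=r^{\sigma-2h}\mu\big(B'_{rt}(x_0+rx)\big)\le Mt^{2h+\varepsilon}\qquad\text{for }x\in B_1',\ t\le1/4.
\]
Together with $\int\tilde m\le C\Lambda$, this gives $I\tilde m\le C(M+\Lambda)$ in $B_1'$. Therefore
\[
\tilde E\le C\Lambda(M+\Lambda).
\]
By Proposition \ref{key},
\[
\tilde\mu(B'_t)\le C\sqrt{\Lambda(M+\Lambda)}\;t^{2h+\varepsilon}\qquad\text{for }t\le1/2.
\]
Scaling back and taking the supremum over $x_0$, we get $M\le C\sqrt{\Lambda(M+\Lambda)}$. Hence $M\le C\Lambda$.

It follows that $\int_{B'_\rho(x)}m\le C\Lambda\rho^{2h+\varepsilon}$ for every ball in $\R^n$. Let $z,z'\in\overline{\R^{n+1}_+}$ and $\delta=|z-z'|$. We split the integral defining $k*m$ at distance $2\delta$ from $z$, and sum over dyadic annuli. Since $0<\varepsilon<1$,
\[
|k*m(z)-k*m(z')|\le C\Lambda\Big(\sum_{j\ge0}(2^{-j}\delta)^\varepsilon+\delta\sum_{j\ge0}(2^j\delta)^{\varepsilon-1}\Big)\le C\Lambda\,\delta^\varepsilon.
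\]
In the same way $k*m\le C\Lambda$. Finally $U=k*m+U_0$, and Lemma \ref{decomp} gives the theorem with $\alpha=\varepsilon$.
\end{proof}

\section{The Liouville theorem and extremal solutions}

\begin{proof}[Proof of Theorem \ref{liouville}]
We may assume $\gamma\ge0$. For $R\ge1$, the function $U(Rz)$ is a stable solution to \eqref{P} with nonlinearity $R^{2s}f$. Theorem \ref{main} gives
\[
[U]_{C^{0,\alpha}(B^+_{R/2})}\le CR^{\gamma-\alpha},
\]
and we let $R\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frac}]
i) Here stability means that $\int f'(u)\varphi^2\le\langle\varphi,(-\Delta)^s\varphi\rangle$ for all $\varphi\in C_c^\infty(B_1')$. Let $U$ be the extension of $u$ by the Poisson kernel $\mathcal P(z)=c\,y^{2s}|z|^{-n-2s}$. By \cite{CS}, there is $d_s>0$ such that $-\lim_{y\to0}y^a\partial_yU=d_s(-\Delta)^su$, and such that
\[
d_s\langle\varphi,(-\Delta)^s\varphi\rangle\le\int y^a|\nabla\Phi|^2
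\]
for every extension $\Phi$ of $\varphi$. So $U$ is a bounded stable solution, with nonlinearity $d_sf$, in every half ball $B_r^+(x_0,0)$ whose flat boundary is compactly contained in $B_1'$.

If $1<\beta<1+(1+a)/n$, then
\[
\|\mathcal P(\,\cdot-(x',0))\|_{L^\beta(B_1^+,\,y^a\mathrm dz)}\le C(1+|x'|)^{-n-2s}.
\]
The estimate follows from Minkowski's inequality, Theorem \ref{main} and a covering argument.

ii) We use the following facts from \cite{RS}. There is $\lambda^*\in(0,+\infty)$ such that, for $0<\lambda<\lambda^*$, problem \eqref{gelfand} has a minimal positive solution $u_\lambda$, which is bounded and stable. As $\lambda\uparrow\lambda^*$, these solutions increase to the extremal solution $u^*\in L^1(\Omega)$. If $\Omega$ is convex, then $u_\lambda\le C\|u_\lambda\|_{L^1(\Omega)}$ within distance $\delta$ of $\partial\Omega$, with $C$ and $\delta>0$ independent of $\lambda$.

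The constant in i) does not depend on the nonlinearity. Hence $\|u_\lambda\|_{C^{0,\alpha}(\Omega')}\le C\|u^*\|_{L^1(\Omega)}$ for every $\Omega'\Subset\Omega$, uniformly in $\lambda$. Both assertions follow by letting $\lambda\uparrow\lambda^*$.
\end{proof}

\end{document}
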